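\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[A shape theorem in the upper tail]{A Shape Theorem for First Passage Percolation Conditioned on the Upper Tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
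Consider first passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\ bounded weights, conditioned on the passage time between two points at distance of order $n$ being too large by a multiple of $n$. Basu, Ganguly and Sly proved that this event has a rate function, and predicted that the conditioned environment has a limiting metric structure. We prove the corresponding shape theorem in every dimension, for weights with a log-concave density. The rescaled distance from the origin converges to a deterministic Finsler distance, whose local norms are the time constants of a field of ergodic laws. This field is the limit of the conditioned environment and the unique minimizer of an entropy functional. It follows that the rate function is strictly convex. The geodesic, in contrast, has no deterministic limit: it stays in a given set of $\delta n^d$ edges with probability $O(\delta)$. The main tool is a strict form of the Pr\'ekopa--Leindler inequality for events that are both convex and increasing.
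\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

First passage percolation, introduced by Hammersley and Welsh \cite{HW}, makes $\Z^d$ a random metric space by giving independent random lengths to its edges. The theory starts from the shape theorem \cite{CD,Kes}: seen from far away, the random metric is a deterministic norm. Most finer questions about the model are posed relative to this limit; see \cite{ADH}.

We ask what replaces the shape theorem when one passage time is forced to be too large. For bounded weights Kesten \cite{Kes} showed that a linear excess over distance $n$ has probability $\exp(-\Theta(n^d))$, so a positive fraction of the environment has to take part. Basu, Ganguly and Sly \cite{BGS} proved that the rate function exists. They were guided by the picture that the conditioned environment has a limiting metric structure, like the one in the shape theorem. They state this as a belief \cite[Section 1.3]{BGS}, and their proof gets by with subsequential limits. Here we prove the conditioned shape theorem for log-concave weights, identify the limit, and determine how far the conditioned geodesic spreads.

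\subsection{Model definitions and statement of results}
Fix $d\ge2$ and a probability measure $\nu$ with support $[a,b]$, where $0\le a<b<\infty$, and with a bounded density $f$. Let $\P$ be the product of copies of $\nu$ on $\Omega=[a,b]^{E(\Z^d)}$. Configurations are written $\tau=(\tau_e)$, and $\theta_z\tau$ is the configuration seen from $z\in\Z^d$. The passage time $T(x,y)$ is the infimum of $\sum_{e\in\pi}\tau_e$ over paths $\pi$ from $x$ to $y$. Points of $\R^d$ are rounded down coordinatewise, $|\cdot|$ is the $\ell^1$ norm, and
\[
T_n(x,y)=\tfrac1n T(nx,ny),\qquad x,y\in\R^d .
\]
By the shape theorem, $T_n(x,y)\to\mu(y-x)$ locally uniformly under $\P$, for a norm $\mu$. Fix $v\in\R^d\setminus\{0\}$ and $t\in(\mu(v),b|v|)$, and put
\[
U_n(s)=\{T_n(0,v)\ge s\},\qquad \P_n=\P(\,\cdot\mid U_n(t)),\qquad r(s)=-\lim_{n\to\infty}n^{-d}\log\P(U_n(s)).
\]
The limit exists by \cite{BGS,Ver}. Expectation under $\P_n$ is written $\E_n$.

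\begin{definition}
The law $\nu$ is \emph{log-concave} if $\log f$ is finite and concave on $(a,b)$.
\end{definition}

Examples are the uniform laws, truncated exponential and Gaussian laws, and Beta laws with both parameters at least $1$.

The limit will be described by a \emph{profile}, by which we mean a measurable family $\rho=(\rho_x)_{x\in\R^d}$ of translation invariant laws on $\Omega$. A profile is \emph{ergodic} if every $\rho_x$ is. Each $\rho_x$ has a time constant $g_x(y)=\lim_k k^{-1}\E_{\rho_x}T(0,ky)$, which is a seminorm bounded by $b|y|$. These seminorms are only measurable in $x$, so we define their Finsler distance by duality. Let $\cL(\rho)$ be the set of Lipschitz functions $\psi:\R^d\to\R$ such that, for almost every $x$, we have $\nabla\psi(x)\cdot y\le g_x(y)$ for all $y$. Set
\[
D_\rho(x,y)=\sup\{\psi(y)-\psi(x):\psi\in\cL(\rho)\}.
\]
If $\rho_x=\P$ for almost every $x$, then $D_\rho(x,y)=\mu(y-x)$. Configurations are compared with profiles through two measures on $\R^d\times\Omega$,
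\[
M_n=M_n(\tau)=n^{-d}\sum_{z\in\Z^d}\delta_{(z/n,\,\theta_z\tau)},\qquad M_\rho=dx\,\rho_x(d\tau).
\]
We call $M_n$ the \emph{empirical field}.

\begin{maintheorem}\label{t:shape}
Let $\nu$ be log-concave. There is a deterministic ergodic profile $\rho$, with distance $D=D_\rho$, for which the following holds. Given $\e,L>0$ and $\Phi\in C_c(\R^d\times\Omega)$, there is $c>0$ such that for all large $n$, with $\P_n$-probability at least $1-e^{-cn}$:
\begin{enumerate}
\item[(i)] $|T_n(0,x)-D(0,x)|\le\e$ and $|T_n(x,v)-D(x,v)|\le \e$ for all $|x|\le L$;
\item[(ii)] $|M_n(\Phi)-M_\rho(\Phi)|\le\e$;
\item[(iii)] $T_n(x,y)\le D(x,y)+\e$ for all $|x|,|y|\le L$, and after resetting a suitable set of at most $\e n^d$ weights to $b$, we have $|T_n(x,y)-D(x,y)|\le\e$ for all such $x,y$.
\end{enumerate}
Moreover $D\ge\mu$ and $D(0,v)=t$. The set
\[
Z=\{x\in\R^d: D(0,x)+D(x,v)=t\}
\]
is compact and has positive Lebesgue measure, and $\rho_x=\P$ for almost every $x\notin Z$.
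\end{maintheorem}

By (i), the set reached from the origin by time $sn$, rescaled by $n$, converges to the ball $\{D(0,\cdot)\le s\}$. The next theorem characterizes $\rho$. We write $\fh(\varrho)$ for the relative entropy per vertex of a translation invariant law $\varrho$ with respect to $\P$; see \eqref{e:specific}.

\begin{maintheorem}\label{t:rate}
Let $\nu$ be log-concave.
\begin{enumerate}
\item[(i)] Up to null sets, $\rho$ is the unique minimizer of $\int\fh(\rho'_x)\,dx$ among ergodic profiles $\rho'$ with $D_{\rho'}(0,v)\ge t$. The minimum is $r(t)$.
\item[(ii)] The function $r$ is strictly convex on $(\mu(v),b|v|)$.
\item[(iii)] If $r$ is differentiable at $t$, which excludes at most countably many $t$, then under $\P_n$ the variable $n^{d-1}(T(0,nv)-tn)$ converges in law to an exponential variable of rate $r'(t)$.
\end{enumerate}
\end{maintheorem}

In the limit the geodesics from $0$ to $v$ fill the set $Z$, which has positive volume. The almost surely unique lattice geodesic $\gamma_n$ from $0$ to $nv$ inherits this freedom.

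\begin{maintheorem}\label{t:geo}
Suppose that $\nu$ is log-concave, or that $f$ is bounded away from zero on $[a,b]$.
\begin{enumerate}
\item[(i)] For every $\e>0$ there is $C$ such that for all large $n$, all edges $e$ and all sets of edges $A$,
\[
\P_n(e\in\gamma_n,\ \tau_e\le b-\e)\le Cn^{1-d},\qquad \P_n(\gamma_n\subset A)\le C|A|\,n^{-d}.
\]
\item[(ii)] Suppose that $\nu$ is log-concave and $r$ is differentiable at $t$. Locate the edge $\{z,z+e_i\}$ at $z$. Then $J_n=\frac1n\E_n\sum_{e\in\gamma_n}\delta_{(e/n,\tau_e)}$ converges vaguely on $\R^d\times(a,b)$ to a nonzero measure, whose first marginal is absolutely continuous and carried by $Z$.
\end{enumerate}
\end{maintheorem}

Both powers of $n$ in Theorem \ref{t:geo}(i) are optimal. With high probability $\gamma_n$ stays in a box with $O(n^d)$ edges and, for small $\e$, uses at least $cn$ edges of weight at most $b-\e$.

Three questions are left open. We do not know whether Theorem \ref{t:shape} holds without log-concavity. We do not know whether the resetting in Theorem \ref{t:shape}(iii) can be omitted when neither $x$ nor $y$ belongs to $\{0,v\}$. We also do not prove convergence in law of the whole curve $\gamma_n/n$.

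\subsection{Background and related works}
After Kesten found the speed $n^d$, Chow and Zhang \cite{CZ} obtained a rate function for the time needed to cross a box. The point-to-point problem was solved in \cite{BGS}. That paper is written for $d=2$, and its method is to dilate a conditioned environment tile by tile. Verges \cite{Ver} treated all dimensions without assuming a density. For weights bounded away from zero he also proved a large deviation principle for the whole metric, with an integral rate function. For unbounded weights the speed can be smaller, and the deviation may then be produced near the endpoints \cite{CGM,CN}.

These results do not give a limit under $\P_n$, for two reasons. First, they say nothing about uniqueness of minimizers. The classical conditional limit theorems \cite{Csi} get uniqueness from strict convexity of entropy under mixtures, but entropy per vertex is affine under mixtures. Second, lowering the weights along one path changes distances macroscopically at a cost of only $e^{-O(n)}$, which is invisible at speed $n^d$.

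In last passage percolation the corresponding event is the lower tail. Its rate function is known in exactly solvable planar models \cite{DZ,Joh}. Basu, Ganguly and Sly \cite{BGS2} showed, without integrability, that the conditioned geodesic does not concentrate around a deterministic curve. The mechanism behind Theorem \ref{t:geo}(i) is theirs: the conditioning pins the passage time to the threshold more tightly than a localized path can manage. We implement it by an integration by parts, which gives the optimal bounds. There has also been recent progress on the regularity of unconditioned planar limit shapes \cite{OAI,JRS}. We use no regularity of $\mu$.

Our main inequality builds on the transport proof of the Pr\'ekopa--Leindler inequality \cite{Kno,McC,Pre}. It also uses the observation that for monotone sets one may take geometric means as well as arithmetic ones \cite{BL,CFM}. Turning an entropy bound into a coupling goes back to Marton \cite{Mar}. The dilation in Section \ref{s:dilate} is that of \cite{BGS}. We carry it out by gluing Lipschitz functions, as is done for random surfaces \cite{CKP}.

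\subsection{A brief outline of the paper}
Theorem \ref{t:shape} follows from three propositions. Here and below, an index $n$ may be restricted to a subsequence.

\begin{proposition}\label{p:env}
Let $\nu$ be log-concave. There is an ergodic profile $\rho$ such that for every $\Phi\in C_c(\R^d\times\Omega)$ and $\e>0$, for some $c>0$ and all large $n$,
\[
\P_n(|M_n(\Phi)-M_\rho(\Phi)|>\e)\le e^{-cn^d}.
\]
\end{proposition}

The second proposition is deterministic.

\begin{proposition}\label{p:hom}
Let $\rho$ be an ergodic profile, and let $\tau^n$ be configurations with $M_n(\tau^n)\to M_\rho$ vaguely. Then every locally uniform limit point of $T_n$ is at most $D_\rho$. If also $D_\rho\ge\mu$, one can reset $o(n^d)$ weights to $b$ so that $T_n\to D_\rho$ locally uniformly.
\end{proposition}

The empirical field cannot see thin shortcuts, so it gives only upper bounds on distances. The third proposition supplies the lower bounds.

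\begin{proposition}\label{p:tight}
For the profile of Proposition \ref{p:env}, we have $D(0,v)=t$, and $\rho_x=\P$ for almost every $x\notin Z$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:shape}]
Part (ii) is Proposition \ref{p:env}. Let $\Phi_1,\Phi_2,\dots$ determine vague convergence. Let $A_{n,j}$ be the part of $U_n(t)$ on which $|M_n(\Phi_i)-M_\rho(\Phi_i)|\le1/j$ for $i\le j$, and $T_n(x,y)\ge\mu(y-x)-1/j$ for $|x|,|y|\le j$. By Proposition \ref{p:env} and \eqref{e:lower} below, $\P_n(A_{n,j})\ge1-e^{-c_jn}$ for large $n$.

It suffices to show that for some $j$, parts (i) and (iii) hold everywhere on $A_{n,j}$ for large $n$. The functions $T_n$ are $b$-Lipschitz in each variable up to $O(1/n)$. By Arzel\`a--Ascoli, it is therefore enough to consider a sequence $\tau^n\in U_n(t)$ with $M_n\to M_\rho$ and with $T_n\to D'\ge\mu$ locally uniformly. Such sequences exist, and Proposition \ref{p:hom} gives
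\[
\mu\le D'\le D,\qquad D'(0,v)\ge t .
\]
In particular $D\ge\mu$, so $Z$ is compact and Proposition \ref{p:hom} gives (iii). If $Z$ were a null set, Proposition \ref{p:tight} would give $D=\mu$ and $t=\mu(v)$, which is false.

For (i) we show that $D'(0,\cdot)\ge D(0,\cdot)$. If $x\in Z$, then
\[
D'(0,x)\ge t-D'(x,v)\ge t-D(x,v)=D(0,x).
\]
Let $x\notin Z$. The metric $D'$ is proper, and it has midpoints because lattice geodesics provide approximate ones. So there is a $D'$-geodesic from $0$ to $x$. Let $y$ be its last point in the closed set $Z$, which contains $0$. On a Euclidean ball disjoint from $Z$ the local time constants equal $\mu$ almost everywhere. Hence $D\le\mu\le D'$ for pairs of points in such a ball. Subdividing the geodesic gives $D(y',x)\le D'(y',x)$ for each of its points $y'$ after $y$, and by continuity also for $y'=y$. Therefore
\[
D(0,x)\le D(0,y)+D(y,x)\le D'(0,y)+D'(y,x)=D'(0,x).
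\]
The same argument applies with $0$ and $v$ exchanged.
\end{proof}

The idea behind Proposition \ref{p:env} is as follows. The passage time is a concave increasing function of the weights, so the upper tail event is convex and increasing. Given two laws supported on it, we can couple them and average the weights without leaving the event. We show that a suitable average has less entropy than the two laws do on average, by a margin that controls the distance between the coupled configurations. Thus any two nearly optimal laws can be coupled to be close on most edges. The dilation of the conditioned law from scale $n$ to a scale $m\gg n$ is nearly optimal, so it is close to $\P_m$. This ties the scales together and gives convergence. The dilated law is made of independent blocks, which gives ergodicity.

For Proposition \ref{p:tight}, we show that near a point outside $Z$ the weights can be resampled without losing near optimality. Uniqueness then forces $\rho_x=\P$ there.

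\subsection{Organization}
Section \ref{s:not} fixes notation. Section \ref{s:prelim} states the strict convexity inequality and proves a gluing lemma. Proposition \ref{p:env} is proved in Section \ref{s:dilate}, and Propositions \ref{p:hom} and \ref{p:tight} in Section \ref{s:metric}. Sections \ref{s:rate} and \ref{s:geo} prove Theorems \ref{t:rate} and \ref{t:geo}. The strict convexity inequality is proved in Section \ref{s:convex}, independently of the other sections. The following notation recurs.

\begin{center}
\begin{tabular}{lll}
\textbf{Notation}&\textbf{Defined in}&\textbf{Meaning}\\\hline
$\cC$, $V_n$, $\Lambda_n$&Section \ref{s:loc}&a large cube; its vertices and edges at scale $n$\\
$K_n(s)$, $I_n(s)$&Section \ref{s:loc}&upper tail event in the cube; its cost\\
$\|h-\psi\|_n$, $\dist$&Section \ref{s:pot}&distances between potentials and between fields\\
$H_n$, $\fh$&Section \ref{s:ent}&relative entropy in the cube and per vertex\\
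$W$, $p_W$&Section \ref{s:glue}&a tile and its slope\\\hline
\end{tabular}
\end{center}

\section{Formal definitions and notations}\label{s:not}

\subsection{Restriction to a cube}\label{s:loc}
By the Harris inequality, $\P$ conditioned on an increasing event stochastically dominates $\P$. Upper bounds for decreasing events therefore survive the conditioning. We need two such bounds.

For bounded weights with no atom at zero, for all $y\in\R^d$ and $\e>0$, there is $c>0$ with $\P(T_n(0,y)\le\mu(y)-\e)\le e^{-cn}$ for large $n$; see \cite{Kes,Tal}. Using a finite net of points, we get for all $\e,L>0$ and large $n$ that
\begin{equation}\label{e:lower}
\P_n\big(T_n(x,y)<\mu(y-x)-\e\text{ for some }|x|,|y|\le L\big)\le e^{-cn}.
\end{equation}
Next, there is $c_0>0$ such that for all $k\ge1$,
\begin{equation}\label{e:count}
\P(\text{some self-avoiding path from $0$ with $k$ edges has weight less than }c_0k)\le e^{-k}.
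\end{equation}
Indeed, the left side is at most $(2de\,\E e^{-\tau_e/c_0})^k$.

Fix any integer $R\ge2|v|$ with $c_0R\ge b|v|+1$. Let $\cC=[-R,R]^d$ and $V_n=n\cC\cap\Z^d$, and let $\Lambda_n$ be the set of edges with both ends in $V_n$. Constants may depend on $R$. Let $\Theta_n$ be the passage time from $0$ to $nv$ using only edges of $\Lambda_n$. It is a concave nondecreasing function of finitely many weights. Put
\[
K_n(s)=\{\Theta_n\ge sn\},\qquad I_n(s)=-\log\P(K_n(s)).
\]
Clearly $U_n(s)\subset K_n(s)$. For large $n$, we have $\Theta_n=T(0,nv)$ off the decreasing event in \eqref{e:count} with $k=Rn$. Hence for all $s$,
\begin{equation}\label{e:compare}
(1-e^{-n})\P(K_n(s))\le\P(U_n(s))\le\P(K_n(s)).
\end{equation}
For $s<b|v|$, making all weights in $\Lambda_n$ close to $b$ shows that $I_n(s)=O(n^d)$. If $\nu$ is log-concave, then $I_n$ is convex, because a measure with log-concave density is log-concave on convex sets \cite{Pre}.

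\subsection{Potentials and empirical fields}\label{s:pot}
A \emph{potential} for $\tau$ on a set of vertices is a real function $h$ with $|h(x)-h(y)|\le\tau_e$ for every edge $e=\{x,y\}$ inside that set. If no set is named, it is $V_n$. Thus $\tau\in K_n(s)$ exactly when $\tau$ has a potential with $h(nv)-h(0)\ge sn$. For $\psi:\cC\to\R$ write
\[
\|h-\psi\|_n=\max_{z\in V_n}|h(z)/n-\psi(z/n)|.
\]
Lipschitz constants on $\R^d$ refer to the $\ell^1$ norm.

A \emph{local function} is a Lipschitz function $\xi:\Omega\to[-1,1]$ of finitely many weights. Choose functions $\varphi_i(x)\xi_i(\tau)$, with $\varphi_i$ continuous, $|\varphi_i|\le1$ and $\xi_i$ local, that span a dense subspace of $C(\cC\times\Omega)$. Define
\[
\dist(M,M')=\sum_{i\ge1}2^{-i}\Big|\int_{\cC\times\Omega}\varphi_i\xi_i\,d(M-M')\Big|.
\]
This metrizes weak convergence of measures of bounded mass on $\cC\times\Omega$, and its balls are convex. Vague convergence of empirical fields is equivalent to convergence in $\dist$ for every $R$. Every limit of empirical fields has Lebesgue measure as first marginal and is invariant under translation of the second coordinate, so it has the form $M_\rho$. Also, for every $\e'>0$ there is $\e>0$ such that for large $n$ and any random pair $(\tau,\tau')$,
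\begin{equation}\label{e:cont}
\E\sum_{e\in\Lambda_n}|\tau_e-\tau'_e|\le\e n^d\quad\Longrightarrow\quad\E\dist(M_n(\tau),M_n(\tau'))\le\e'.
\end{equation}
This holds term by term in the definition of $\dist$.

\begin{lemma}\label{l:pigeon}
Let $A_n\subset K_n(t)$ be events of positive probability. Along a subsequence there are events $G_n\subset A_n$ with $\P(G_n)\ge\P(A_n)/n$, a measure $M$, and a $b$-Lipschitz function $\psi$ on $\cC$ with $\psi(v)-\psi(0)\ge t$, such that the following holds. Uniformly in $\tau\in G_n$, we have $\dist(M_n(\tau),M)\to0$, and $\tau$ has a potential $h$ with $\|h-\psi\|_n\to0$.
\end{lemma}

\begin{proof}
Let $h$ be the passage time from $0$ within $V_n$. The map $z/n\mapsto h(z)/n$ extends to a $b$-Lipschitz function on $\cC$ vanishing at $0$. This function and the restriction of $M_n$ to $\cC\times\Omega$ form a point of a fixed compact metric space. Cover that space by $n$ balls whose radii tend to $0$, and let $G_n$ be the most likely of the corresponding parts of $A_n$. Pass to a subsequence on which the centres converge.
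\end{proof}

The class $\cL(\rho)$ contains the constants. It is closed under negation, addition of constants, maxima, minima and locally uniform limits. The last holds because the gradients converge weakly. Consequently $D_\rho(x,\cdot)\in\cL(\rho)$ for every $x$.

\subsection{Entropy}\label{s:ent}
For a law $Q$ on $\Omega$ and a finite set of edges $\Lambda$, let $H(Q;\Lambda)$ be the relative entropy of the marginal of $Q$ on $\Lambda$ with respect to that of $\P$. It is convex and lower semicontinuous in $Q$, and superadditive over disjoint sets of edges. It is at most $\log\sup dQ/d\P$. It is at least $-\log\P(A)$ if $A$ depends only on $\Lambda$ and $Q(A)=1$. We write $H_n(Q)=H(Q;\Lambda_n)$.

Let $\Gamma_L$ consist of the edges $\{z,z+e_i\}$ with $z\in[0,L)^d$ and $1\le i\le d$. For translation invariant $\varrho$, superadditivity gives
\begin{equation}\label{e:specific}
\fh(\varrho):=\lim_{L\to\infty}L^{-d}H(\varrho;\Gamma_L)=\sup_LL^{-d}H(\varrho;\Gamma_L).
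\end{equation}

\section{Technical preliminaries}\label{s:prelim}

\subsection{Strict convexity}
Let $\bar F(w)=\nu([w,b])$, and let $\lambda=f/\bar F$ be the hazard rate. If $\nu$ is log-concave, then $\lambda$ is continuous and strictly increasing on $(a,b)$. Indeed, in
\[
\frac1{\lambda(w)}=\int_0^{b-w}\frac{f(w+s)}{f(w)}\,ds
\]
the integrand is positive and nonincreasing in $w$, and the range shrinks strictly.

\begin{proposition}\label{p:convex}
Let $\nu$ be log-concave, let $\Lambda$ be finite, and let $\Theta:[a,b]^\Lambda\to\R$ be continuous, concave and nondecreasing. Let $Q_0,Q_1$ have finite entropy on $\Lambda$, with $Q_i(\Theta\ge s_i)=1$. Then there is a coupling $(\tau,\tau')$ of $Q_0$ and $Q_1$ such that
\begin{equation}\label{e:convex}
\E\sum_{e\in\Lambda}\log\cosh\Big(\frac14\log\frac{\lambda(\tau_e)}{\lambda(\tau'_e)}\Big)\le\frac{H(Q_0;\Lambda)+H(Q_1;\Lambda)}2+\log\P\Big(\Theta\ge\frac{s_0+s_1}2\Big).
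\end{equation}
\end{proposition}

The proof is postponed to Section \ref{s:convex}. We use the following consequence.

\begin{corollary}\label{c:convex}
For every $\e>0$ there is $c>0$ with the following property. If $\Lambda=\Lambda_n$ and the right side of \eqref{e:convex} is at most $cn^d$, then the coupling satisfies $\E\sum_{e\in\Lambda_n}|\tau_e-\tau'_e|\le\e n^d$.
\end{corollary}

\begin{proof}
Fix $s>0$. An interval of length at least $s$ in $(a,b)$ contains an interval of length $s/3$ in $[a+s/3,b-s/3]$. By compactness, $\log\lambda$ increases across such intervals by at least a positive constant. So each edge with $|\tau_e-\tau'_e|\ge s$ contributes at least some $c(s)>0$ to \eqref{e:convex}. Thus $\E\sum|\tau_e-\tau'_e|\le s|\Lambda_n|+bcn^d/c(s)$. Choose $s$ and then $c$.
\end{proof}

\subsection{Gluing potentials}\label{s:glue}
Let $\psi$ be $b$-Lipschitz on $\cC$. Fix $\kappa,\beta\in(0,1/4)$ and put $\eta=\kappa\beta$. Partition $\cC$ into cubes of side $\delta\le1$, called \emph{tiles}, and let $W(x)$ be the tile containing $x$. Let $p_W$ be the average of $\nabla\psi$ over the tile $W$. Call $W$ \emph{flat} if
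\[
\osc_{x\in W}\,(\psi(x)-p_W\cdot x)\le\eta\delta .
\]
Almost every $x$ is a point of differentiability of $\psi$ and a Lebesgue point of $\nabla\psi$. Hence, as $\delta\to0$,
\begin{equation}\label{e:flat}
p_{W(x)}\to\nabla\psi(x)\text{ for a.e. }x,\quad\text{and the proportion of flat tiles tends to }1.
\end{equation}

Now take integers $\ell\ge1/\beta$ and $m\ge\ell/(\beta\delta)$. Partition $\Z^d$ into a grid of cubes of $\ell^d$ vertices, called \emph{blocks}. A block $B$ is \emph{interior} if it lies in $mW$ for a flat tile $W$, at distance at least $\beta\delta m$ from the complement of $mW$. It is \emph{good} for $\tau$ if in addition $\tau$ has a potential $h_B$ on $B$ with
\[
\osc_{z\in B}\,(h_B(z)-p_W\cdot z)\le2\eta\ell .
\]
The \emph{core} of $B$ consists of its vertices at distance more than $\beta\ell$ from $\Z^d\setminus B$. Let $S$ be the set of edges of $\Lambda_m$ that are not contained in the core of a good block.

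\begin{lemma}\label{l:glue}
There is $C_0=C_0(d,b,R)$ such that the following hold.
\begin{enumerate}
\item[(a)] If $\tau'=\tau$ on $\Lambda_m\setminus S$ and $\tau'\ge(1-\kappa)b$ on $S$, then $\tau'$ has a potential $h$ with $\|h-\psi\|_m\le C_0\kappa$.
\item[(b)] If at most a proportion $\beta$ of the tiles are not flat, and at most $\beta(m/\ell)^d$ interior blocks are not good, then $|S|\le C_0\beta m^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), note that interior blocks cover all but a proportion $O(\beta)$ of a flat tile, and that the core covers all but a proportion $O(\beta)$ of a block.

For (a), assume $\psi(0)=0$ and let $\Psi(z)=m\psi(z/m)$. For each flat tile choose an affine function $A_W$ of slope $p_W$ with $|A_W-\Psi|\le\eta\delta m$ on $mW$. On the core of a good block $B\subset mW$ define $h_0=h_B+c_B$, with the constant chosen so that $|h_0-A_W|\le\eta\ell$. Then $|h_0-\Psi|\le2\eta\delta m$ on all these cores.

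Let $x,y$ lie in such cores. If they are in the same core, then $|h_0(x)-h_0(y)|\le b|x-y|$. If they are in different cores of one tile, this bound holds with error $2\eta\ell$, and $|x-y|\ge\beta\ell$. If they are in different tiles, it holds with error $4\eta\delta m$, and $|x-y|\ge\beta\delta m$. So $h_0$ is $(b+4\kappa)$-Lipschitz.

Extend $h_0$ to $V_m$ with the same Lipschitz constant, and truncate it to lie between $\Psi-2\eta\delta m$ and $\Psi+2\eta\delta m$. The truncation preserves the Lipschitz constant and the values on the cores. Put
\[
h=\frac{(1-\kappa)b}{b+4\kappa}\,h_0 .
\]
The increment of $h$ is at most $\tau_e$ on edges off $S$, and at most $(1-\kappa)b$ on all edges. So $h$ is a potential for $\tau'$. Since $|\Psi|\le bdRm$, we have $|h-\Psi|\le C_0\kappa m$.
\end{proof}

Below, $\nu^\kappa$ denotes $\nu$ conditioned to be at least $(1-\kappa)b$. Its density with respect to $\nu$ is at most $e^{C_\kappa}$, where $C_\kappa=-\log\nu([(1-\kappa)b,b])<\infty$.

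\section{Comparing the conditioned laws at different scales}\label{s:dilate}

We first dilate an environment from scale $n$ to scale $m$, keeping track of its local statistics. In the next proposition, as in Lemma \ref{l:pigeon}, $t$ may be any number in $(0,b|v|)$. For a local function $\xi$ let $A_L\xi=L^{-d}\sum_{y\in[0,L)^d}\xi\circ\theta_y$.

\begin{proposition}\label{p:dilate}
Let $G_n,M,\psi$ be as in Lemma \ref{l:pigeon}, and suppose that $-n^{-d}\log\P(G_n)\to\hat r<\infty$. For every $\e>0$ there are a tiling of $\cC$ and, for all large $m$, laws $Q_m$ on $\Omega$ such that:
\begin{enumerate}
\item[(a)] $Q_m(K_m(t-\e))=1$ and $H_m(Q_m)\le(\hat r+\e)m^d$;
\item[(b)] $\dist(\E_{Q_m}M_m,M)\le\e$;
\item[(c)] for every local function $\xi$ there is a function $c_\xi$ on $\cC$, constant on tiles, with
\[
\limsup_{L\to\infty}\ \limsup_{m\to\infty}\ m^{-d}\sum_{z\in V_m}\E_{Q_m}\big|A_L\xi(\theta_z\tau)-c_\xi(z/m)\big|\le\e .
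\]
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\kappa$, $\beta$ and $\delta$ small, in this order, and then $n$ large. Constants $C$ do not depend on these choices. By \eqref{e:flat} we may assume that at most a proportion $\beta$ of the tiles are not flat.

Let $\ell=\lfloor\delta n\rfloor$. For each flat tile fix a lattice cube $B_W\subset nW$ with $\ell^d$ vertices, and let $\pi_W$ be the marginal of $\P(\cdot\mid G_n)$ on its edges. The cubes are disjoint, so the entropies of the $\pi_W$ add up to at most $-\log\P(G_n)$. For $\tau\in G_n$, the potential of Lemma \ref{l:pigeon} satisfies
\[
\osc_{B_W}(h(z)-p_W\cdot z)\le\eta\delta n+2n\|h-\psi\|_n\le2\eta\ell .
\]

At scale $m$, fill each interior block of $mW$ with an independent sample of $\pi_W$. By the last display all interior blocks are good. So $S$ is deterministic and $|S|\le C_0\beta m^d$. Give the edges of $S$ new independent weights with law $\nu^\kappa$, and give the edges outside $\Lambda_m$ independent weights with law $\nu$. This defines $Q_m$.

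(a) By Lemma \ref{l:glue}, $Q_m$ is carried by $K_m(t-3C_0\kappa)$ for large $m$. A tile has at most $(\delta m/\ell)^d$ interior blocks, so
\[
H_m(Q_m)\le-(\delta m/\ell)^d\log\P(G_n)+C_\kappa C_0\beta m^d .
\]
This proves (a).

(b) Take $\varphi$ continuous with $|\varphi|\le1$, and $\xi$ local. Each vertex $z$ of an interior block of $mW$ is a copy of a vertex $z'\in B_W$, and $z/m$ and $z'/n$ both lie in $W$. If $\xi\circ\theta_z$ depends only on the core of that block, its law is that of $\xi\circ\theta_{z'}$ given $G_n$. For large $n$ and $m$, each flat tile has $(1+O(\beta))(m/n)^d$ interior blocks, and the vertices not accounted for form a proportion $O(\beta)$ at either scale. So the integrals of $\varphi\xi$ over $\cC\times\Omega$ against $\E_{Q_m}M_m$ and $\E[M_n\mid G_n]$ differ by at most $C\beta+C\max_W\osc_W\varphi$. Only finitely many test functions matter at precision $\e$, and $\E[M_n\mid G_n]\to M$. This proves (b).

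(c) On the union of the interior blocks of $mW$, the weights are the restriction of an $\ell$-periodic, finitely dependent field whose law does not depend on $m$. Let $c_\xi$ on $W$ be the mean of $\xi\circ\theta_z$ in this field, averaged over a period. Let $c_\xi=0$ on tiles that are not flat. In the periodic field, $\E|A_L\xi\circ\theta_z-c_\xi|\to0$ as $L\to\infty$, uniformly in $z$. For fixed $L$ and large $m$ this covers all but $C\beta m^d$ of the vertices $z\in V_m$. Each remaining vertex contributes at most $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:env}]
\emph{Step 1: the rate.} The function $r^*=\limsup n^{-d}I_n$ is convex and finite on $(0,b|v|)$, hence continuous there. Take a subsequence along which $n^{-d}I_n(t)$ tends to its lower limit $\hat r$. Apply Lemma \ref{l:pigeon} to $A_n=K_n(t)$, and fix the resulting measure $M$. Proposition \ref{p:dilate}(a) gives $r^*(t-\e)\le\hat r+\e$ for every $\e>0$, so $r^*(t)=\hat r$. This works at every level. With \eqref{e:compare} we recover the existence of the rate function:
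\begin{equation}\label{e:rate}
n^{-d}I_n(s)\to r(s)\quad\text{for }s\in(0,b|v|),\qquad r\text{ is convex and continuous.}
\end{equation}

\emph{Step 2: stability.} Call a law $Q$ \emph{$\e$-optimal at scale $m$} if
\[
Q(K_m(t-\e))=1,\qquad H_m(Q)\le(r(t)+\e)m^d .
\]
For every $\e>0$ and large $m$, both $\P_m$ and the law $Q_m$ of Proposition \ref{p:dilate} are $\e$-optimal. For two $\e$-optimal laws and $\Theta=\Theta_m$, the right side of \eqref{e:convex} is at most $(r(t)+\e-r(t-\e)+o(1))m^d$. By Corollary \ref{c:convex}, for any $\e'>0$, if $\e$ is small enough and $m$ is large, the two laws have a coupling with
\begin{equation}\label{e:couple}
\E\sum_{e\in\Lambda_m}|\tau_e-\tau'_e|\le\e'm^d .
\end{equation}
Take one of them to be $Q_m$, and use \eqref{e:cont} and Proposition \ref{p:dilate}(b). We find that for every $\e'>0$ there is $\e>0$ such that, for all large $m$,
\begin{equation}\label{e:stable}
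Q\text{ is $\e$-optimal at scale }m\quad\Longrightarrow\quad\dist(\E_QM_m,M)\le\e'.
\end{equation}

\emph{Step 3: convergence.} Suppose that for some $\e>0$ the event $A_n=U_n(t)\cap\{\dist(M_n,M)>\e\}$ has $\P_n(A_n)\ge e^{-o(n^d)}$ along a subsequence. Lemma \ref{l:pigeon} gives events $G_n\subset A_n$ on which $M_n$ converges uniformly to some $M'\ne M$. The laws $\P(\cdot\mid G_n)$ are eventually $\e''$-optimal for every $\e''>0$, and their mean empirical fields tend to $M'$. This contradicts \eqref{e:stable}. Hence
\[
\P_n(\dist(M_n,M)>\e)\le e^{-cn^d}
\]
for some $c>0$ and all large $n$. The law $\P_n$ does not depend on $R$, so the limits for different $R$ are consistent. They are the restrictions of $M_\rho$ for a single profile $\rho$.

\emph{Step 4: ergodicity.} Let $\xi$ be local, and couple $\P_m$ and $Q_m$ as in \eqref{e:couple}. Then
\[
\limsup_{m\to\infty}m^{-d}\sum_{z\in V_m}\E|A_L\xi(\theta_z\tau)-A_L\xi(\theta_z\tau')|\le C_\xi\e',
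\]
with $C_\xi$ independent of $L$. By Step 3 and Proposition \ref{p:dilate}(c),
\[
\limsup_{L\to\infty}\int_\cC\E_{\rho_x}|A_L\xi-c_\xi(x)|\,dx\le\e+C_\xi\e'.
\]
By the ergodic theorem, $A_L\xi$ converges in $L^1(\rho_x)$ to the conditional expectation $\bar\xi_x$ of $\xi$ given the invariant events. The number $c_\xi(x)$ is not random, so
\[
\int_\cC\E_{\rho_x}|\bar\xi_x-\E_{\rho_x}\xi|\,dx\le2(\e+C_\xi\e').
\]
The right side can be made arbitrarily small. Applying this to a countable family of local functions with dense span, we see that $\rho_x$ is ergodic for almost every $x$. Set $\rho_x=\P$ on the exceptional set.
\end{proof}

\section{From the environment to the metric}\label{s:metric}

The next lemma says that every function in $\cL(\rho)$ can be approximated by a potential after a sparse modification of the weights.

\begin{lemma}\label{l:realize}
Let $\rho$ be an ergodic profile, $\psi\in\cL(\rho)$ and $\kappa,\e\in(0,1/4)$. There is $\e_1>0$ such that the following holds for large $n$. If $\dist(M_n(\tau),M_\rho)\le\e_1$, then there is a set $S=S(\tau)\subset\Lambda_n$, depending measurably on $\tau$, with $|S|\le\e n^d$ and the following property. Every $\tau'$ that equals $\tau$ on $\Lambda_n\setminus S$ and is at least $(1-\kappa)b$ on $S$ has a potential with $\|h-\psi\|_n\le C_0\kappa$.
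\end{lemma}

\begin{proof}
Choose $\beta\in(0,1/4)$ with $C_0\beta\le\e$, and let $\eta=\kappa\beta$. Let $B=[0,\ell)^d\cap\Z^d$, and let $T_B$ be the passage time within $B$. Define the open event
\[
\mathcal G_\ell(p)=\{T_B(z,z')>p\cdot(z'-z)-2\eta\ell\ \text{ for all }z,z'\in B\}.
\]
On this event $h_B(z')=\min_{z\in B}(p\cdot z+T_B(z,z'))$ is a potential on $B$ with $-2\eta\ell\le h_B(z')-p\cdot z'\le0$.

By the shape theorem for ergodic bounded weights \cite{Boi},
\[
\ell^{-1}\max_{z,z'\in B}|T(z,z')-g_x(z'-z)|\to0\quad\text{in $\rho_x$-probability.}
\]
(For a single pair $z=\ell y$, $z'=\ell y'$ this follows from Kingman's theorem, the limit being translation invariant. The Lipschitz bound on $T$ gives uniformity.) Also $T_B\ge T$, and $g_x(y)\ge\nabla\psi(x)\cdot y$. So for almost every $x$,
\[
|p-\nabla\psi(x)|\le\eta\quad\Longrightarrow\quad\lim_{\ell\to\infty}\rho_x(\mathcal G_\ell(p))=1 .
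\]
By \eqref{e:flat} we can therefore choose $\delta$, and then $\ell\ge1/\beta$, with two properties. At most a proportion $\beta$ of the tiles are not flat, and the closed set
\[
\mathcal F=(\cC\times\Omega)\setminus\bigcup_W\big(\operatorname{int}W\times\mathcal G_\ell(p_W)\big)
\]
has $M_\rho(\mathcal F)<\beta$. The mass of a closed set is upper semicontinuous. So for small $\e_1$, fewer than $\beta n^d$ vertices $z\in V_n$ have $(z/n,\theta_z\tau)\in\mathcal F$.

If an interior block $z+B$ is not good, then $z$ is such a vertex. Hence for one of the $\ell^d$ translates of the grid, at most $\beta(n/\ell)^d$ interior blocks are not good. Take the first such translate and apply Lemma \ref{l:glue}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hom}]
Suppose that $T_n\to D'$. Fix $x_0$, and put $\psi=D'(x_0,\cdot)$ and $h=T(nx_0,\cdot)$. Let $T^L$ be the passage time within $[-L,L]^d$. For $y\in\Z^d$ and $L\ge|y|$,
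\[
h(z+y)-h(z)\le T^L(0,y)\circ\theta_z .
\]
Multiply by $n^{-d}\varphi(z/n)$, where $0\le\varphi\in C^1_c(\R^d)$, and sum over $z$. Summing by parts on the left and letting $n\to\infty$ gives
\[
\int\varphi(x)\,\nabla\psi(x)\cdot y\,dx\le\int\varphi(x)\,\E_{\rho_x}T^L(0,y)\,dx .
\]
Let $L\to\infty$. Then replace $y$ by $ky$, divide by $k$ and let $k\to\infty$. We get $\nabla\psi(x)\cdot y\le g_x(y)$ for almost every $x$ and all integer $y$, and hence for all $y$. So $\psi\in\cL(\rho)$, and $D'\le D_\rho$.

Now assume that $D_\rho\ge\mu$, and fix $j$. Take $R$ so large that $D_\rho(x,y)\ge2bj$ for $|x|\le j$ and $y\in\partial\cC$. For each $x$ in a finite net of $\{|x|\le j\}$, apply Lemma \ref{l:realize} to $D_\rho(x,\cdot)$. Reset all the resulting sets of edges to $b$. All the potentials remain valid, since weights only increase. Follow a path from $nx$ to $ny$ until it ends or reaches the boundary of $V_n$. The potential then gives
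\[
T_n(x,y)\ge\min\{D_\rho(x,y),2bj\}-2C_0\kappa-o(1),
\]
and the minimum equals $D_\rho(x,y)$ when $|y|\le j$. Thus, for large $n$, resetting at most $n^d/j$ weights makes $T_n\ge D_\rho-1/j$ for $|x|,|y|\le j$. Let $j\to\infty$ slowly with $n$. By \eqref{e:cont} the modified configurations still satisfy $M_n\to M_\rho$, so the first part gives the matching upper bound.
\end{proof}

We also need to know that such modifications cost little entropy.

\begin{lemma}\label{l:cost}
Let $\rho$ be an ergodic profile, $\psi\in\cL(\rho)$ and $\e>0$. There is $\e_1>0$ such that the following holds for large $n$. If $G=\{\dist(M_n,M_\rho)\le\e_1\}$ has positive probability, then there is a law $Q$ with
\[
dQ/d\P\le e^{\e n^d}/\P(G)
\]
under which, almost surely, $\dist(M_n,M_\rho)\le\e$ and there is a potential with $\|h-\psi\|_n\le\e$.
\end{lemma}

\begin{proof}
Fix $\kappa$ with $C_0\kappa\le\e$, and apply Lemma \ref{l:realize} with a small number $\e_2$ in place of $\e$. We may take $\e_1\le\e/2$. Sample $\tau$ from $\P(\cdot\mid G)$, and replace the weights in $S(\tau)$ by independent samples of $\nu^\kappa$. Let $Q$ be the resulting law. Summing over the possible values of $S(\tau)$ gives
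\[
\frac{dQ}{d\P}\le\frac1{\P(G)}\sum_{S\subset\Lambda_n,\ |S|\le\e_2n^d}e^{C_\kappa|S|}.
\]
For small $\e_2$ the sum is at most $e^{\e n^d}$, and by \eqref{e:cont} the empirical field moves by at most $\e/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tight}]
By Proposition \ref{p:env} there are $\tau^n\in U_n(t)$ with $M_n\to M_\rho$. Proposition \ref{p:hom} then gives $D(0,v)\ge t$.

We next note that $r(t)>0$. Otherwise, Corollary \ref{c:convex} with $\Theta\equiv0$ would couple $\P_n$ and $\P$ at distance $o(n^d)$ in every cube. Then $\rho_x=\P$ almost everywhere, and $\mu(v)=D(0,v)\ge t$, which is false. Since $r$ is convex and vanishes on $(0,\mu(v))$, it follows that $r(s)>r(t)$ for $s\in(t,b|v|)$.

For our profile, the event $G$ of Lemma \ref{l:cost} has $\P(G)\ge\P(U_n(t))/2$ for large $n$. So the law $Q$ of that lemma satisfies
\begin{equation}\label{e:density}
dQ/d\P\le e^{(r(t)+2\e)n^d}.
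\end{equation}
Suppose that $D(0,v)>s>t$, and take $\psi=D(0,\cdot)$. For small $\e$ the law $Q$ is carried by $K_n(s)$, so $r(s)\le r(t)+2\e$. Letting $\e\to0$ gives a contradiction. Hence $D(0,v)=t$.

Let $x_0\notin Z$. Choose $u$ with $t-D(x_0,v)<u<D(0,x_0)$, and define
\[
\psi(x)=\min\big\{D(0,x),\ \max\{u,\,t-D(x,v)\}\big\}.
\]
Then $\psi\in\cL(\rho)$, $\psi(0)=0$ and $\psi(v)=t$. Moreover $\psi=u$ on an open ball $O$ around $x_0$. Take $R$ large enough that $O\subset\cC$, and let $Q$ and $h$ be as in Lemma \ref{l:cost}.

Let $\chi:\R\to\R$ be continuous, constant on $[(u-\e)n,(u+\e)n]$, and of slope $1$ elsewhere. Then $\chi\circ h$ is a potential. It is constant on $nO$, and for large $n$ it increases by at least $(t-5\e)n$ from $0$ to $nv$. It remains a potential whatever the weights inside $nO$ are. Resample these weights independently from $\nu$, and call the new law $Q'$.

Resampling averages the density, so \eqref{e:density} holds for $Q'$. Thus $Q'$ is $5\e$-optimal. By \eqref{e:stable}, $\E_{Q'}M_n$ is as close to $M_\rho$ as we wish when $\e$ is small and $n$ is large. On the other hand, $\E_{Q'}M_n$ converges vaguely to $dx\,\P(d\tau)$ on $O\times\Omega$. Hence $\rho_x=\P$ for almost every $x\in O$.
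\end{proof}

\section{The rate function}\label{s:rate}

\begin{proof}[Proof of Theorem \ref{t:rate}(i)]
For a tile $W$, write $\rho_W$ for the average of $\rho_x$ over $x\in W$.

We first show that $\int\fh(\rho_x)\,dx\le r(t)$. The translates of $\Gamma_L$ fall into $L^d$ families of disjoint sets, so
\[
\sum_{z:\,z+\Gamma_L\subset\Lambda_n}H(\P_n;z+\Gamma_L)\le L^dH_n(\P_n)\le L^d(r(t)+o(1))n^d .
\]
The law of $\theta_z\tau$ under $\P_n$, averaged over $z\in nW$, converges to $\rho_W$. Convexity and lower semicontinuity give $\int_\cC L^{-d}H(\rho_{W(x)};\Gamma_L)\,dx\le r(t)$. As $\delta\to0$, we have $\rho_{W(x)}\to\rho_x$ weakly for almost every $x$. Let $\delta\to0$, $L\to\infty$ and $R\to\infty$ in turn, using Fatou's lemma.

Now let $\rho'$ be an ergodic profile with $D_{\rho'}(0,v)\ge t$ and $I=\int\fh(\rho'_x)\,dx<\infty$. We claim that for every $\e_1>0$,
\begin{equation}\label{e:levelthree}
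\P(\dist(M_n,M_{\rho'})\le\e_1)\ge e^{-(I+o(1))n^d}.
\end{equation}
To see this, fix a tiling and $L$. For each $z\in L\Z^d$ such that $z+\Gamma_L$ lies in some $nW$, put on $z+\Gamma_L$ an independent sample of the marginal of $\rho'_W$. Give all other edges independent weights with law $\nu$. Apply the law of large numbers under this new law. The logarithm of its density, divided by $n^d$, converges in probability to $\int_\cC L^{-d}H(\rho'_{W(x)};\Gamma_L)\,dx$. This is at most $I$, by convexity and \eqref{e:specific}. The empirical field converges in probability to a measure that is within $\e_1/2$ of $M_{\rho'}$ if $\delta$ is small and $L$ is large. A change of measure gives \eqref{e:levelthree}.

Apply Lemma \ref{l:cost} to $\rho'$ and $\psi=D_{\rho'}(0,\cdot)$. For large $n$, the resulting law is carried by $K_n(t-3\e)$, has entropy at most $(I+2\e)n^d$, and has mean empirical field within $\e$ of $M_{\rho'}$. Letting $\e\to0$ gives $I\ge r(t)$. If $I=r(t)$, the law is $3\e$-optimal, and \eqref{e:stable} gives $\rho'=\rho$ almost everywhere on every cube. Finally $\rho$ itself is admissible, so its entropy equals $r(t)$.
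\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rate}(ii) and (iii)]
Suppose that $r$ is affine on $[t_0,t_1]\subset(\mu(v),b|v|)$. Take $\Theta=\Theta_n$ and $Q_i=\P(\cdot\mid U_n(t_i))$. The right side of \eqref{e:convex} is then $o(n^d)$. By Corollary \ref{c:convex} and \eqref{e:cont}, the two levels have the same profile on every cube. They therefore have the same distance $D$, and $t_0=D(0,v)=t_1$. This proves (ii).

For (iii), put $\Delta=T(0,nv)-tn$. By \eqref{e:compare}, uniformly in $x\ge0$,
\[
\P_n(n^{d-1}\Delta\ge x)=(1+o(1))\exp\big(-[I_n(t+xn^{-d})-I_n(t)]\big).
\]
Fix a small $s>0$. By convexity,
\[
x\,\frac{I_n(t)-I_n(t-s)}{sn^d}\le I_n(t+xn^{-d})-I_n(t)\le x\,\frac{I_n(t+s)-I_n(t)}{sn^d},
\]
where the upper bound requires $x\le sn^d$. Letting $n\to\infty$ and then $s\to0$ proves (iii). The lower bound holds for all $x\ge0$, so $n^{d-1}\Delta$ has an exponential tail, uniformly in large $n$.
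\end{proof}

\section{Delocalization of the geodesic}\label{s:geo}

We keep the notation $\Delta=T(0,nv)-tn$, and write $\bar\tau=\E\tau_e$. Under either hypothesis of Theorem \ref{t:geo},
\begin{equation}\label{e:cheeger}
\bar F(1-\bar F)\le Cf\quad\text{on }(a,b).
\end{equation}
This is clear if $f$ is bounded below. In the log-concave case $f/\bar F$ increases and, by symmetry, $f/(1-\bar F)$ decreases. Use the first fact above the median and the second below it.

\begin{lemma}\label{l:excess}
There is $c>0$ such that for all large $n$, and all $s\ge t$ with $\P(U_n(s))>0$,
\[
\E\Big[\sum_{e\in\Lambda_n}(\tau_e-\bar\tau)\ \Big|\ U_n(s)\Big]\ge cn^d .
\]
\end{lemma}

\begin{proof}
By stochastic domination we can couple a conditioned configuration $\tau$ with an unconditioned one $\tau^\circ\le\tau$. Put $m_e=\E(\tau_e-\tau^\circ_e)\ge0$ and $\e=(t-\mu(v))/5$. Choose $k$ and $L$ so that $y=\lfloor kv\rfloor$ satisfies
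\[
b|y-kv|\le\e k,\qquad \E\, T^L(0,y)\le(\mu(v)+\e)k .
\]
Let $z\in\Z^d$ with $b|z|\le\e n$, and let $N=\lfloor n/k\rfloor$. Join $0$ to $nv$ through the points $z+jy$, $0\le j\le N$. The first and last pieces together take time at most $3\e n+O(1)$. For the other pieces use the geodesic of $\tau^\circ$ in the box $z+jy+[-L,L]^d$. Taking expectations,
\[
tn\le(\mu(v)+4\e)n+O(1)+\sum_{j<N}\ \sum_{e\subset z+jy+[-L,L]^d}m_e .
\]
So the double sum is at least $\e n/2$. All its edges lie in $\Lambda_n$, because $\e<b|v|/5$ and $R\ge2|v|$. Now sum over the at least $cn^d$ values of $z$. Each edge is counted at most $N(2L+1)^d$ times, which gives $\sum_{e\in\Lambda_n}m_e\ge c'n^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:geo}]
As a function of $\tau_e$, the positive part $\Delta_+$ is Lipschitz, with derivative $\one_{U_n(t)}\one_{\{e\in\gamma_n\}}$ almost everywhere. Let $\chi$ be absolutely continuous on $[a,b]$, with $\chi(b)=0\le\chi(a)$. Integration by parts in $\tau_e$ gives
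\begin{equation}\label{e:ibp}
\E_n\Big[\one_{\{e\in\gamma_n\}}\frac{\chi(\tau_e)}{f(\tau_e)}\Big]\le-\E_n\Big[\Delta\,\frac{\chi'(\tau_e)}{f(\tau_e)}\Big],
\end{equation}
with equality if $\chi(a)=0$. We use three choices of $\chi$.

First let $\chi(w)=\int_w^b(s-\bar\tau)f(s)\,ds$, which vanishes at $a$ and $b$. It is the covariance of $\tau_e$ and $\one_{\{\tau_e>w\}}$, so $0\le\chi\le b\bar F(1-\bar F)\le Cf$ by \eqref{e:cheeger}. Also $\E_n|\gamma_n|\le Cn$, by \eqref{e:count} and the Harris inequality. Summing \eqref{e:ibp} over $e\in\Lambda_n$ and using Lemma \ref{l:excess}, we get
\[
Cn\ge\E_n\Big[\Delta\sum_{e\in\Lambda_n}(\tau_e-\bar\tau)\Big]=\int_0^\infty\E_n\Big[\one_{\{\Delta\ge x\}}\sum_{e\in\Lambda_n}(\tau_e-\bar\tau)\Big]dx\ge cn^d\,\E_n\Delta .
\]
Thus $\E_n\Delta\le Cn^{1-d}$.

Next let $\chi=\bar F$. Then \eqref{e:ibp} gives
\[
\frac{\bar F(b-\e)}{\sup f}\,\P_n(e\in\gamma_n,\ \tau_e\le b-\e)\le\E_n\Delta\le Cn^{1-d},
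\]
which is the first bound in (i). For the second, fix $t'$ and $\e$ with $t<t'<(b-\e)|v|$. By Markov's inequality, $T(0,nv)\le t'n$ outside an event of $\P_n$-probability at most $Cn^{-d}$. In that case $\gamma_n$ has at least
\[
|v|n-d-t'n/(b-\e)\ge c_1n
\]
edges of weight at most $b-\e$, for some $c_1>0$. The expected number of such edges in $A$ is at most $C|A|n^{1-d}$. So $\P_n(\gamma_n\subset A)\le C|A|n^{-d}$.

For (ii), let $\chi\in C^1_c(a,b)$ and $\varphi\in C_c(\R^d)$. By \eqref{e:ibp},
\[
\int\varphi(x)\frac{\chi(w)}{f(w)}\,J_n(dx,dw)=-\E_n\Big[n^{d-1}\Delta\cdot n^{-d}\sum_e\varphi(e/n)\frac{\chi'(\tau_e)}{f(\tau_e)}\Big].
\]
The second factor on the right is bounded, and it converges in probability by Proposition \ref{p:env}. By the proof of Theorem \ref{t:rate}(iii), the first factor is uniformly integrable and its mean tends to $1/r'(t)$. So the left side converges to
\begin{equation}\label{e:flux}
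-\frac1{r'(t)}\int\varphi(x)\sum_{i=1}^d\E_{\rho_x}\Big[\frac{\chi'}{f}\big(\tau_{\{0,e_i\}}\big)\Big]\,dx .
\end{equation}
The measures $J_n$ have bounded mass, and $f$ is continuous and positive on $(a,b)$. Hence $J_n$ converges vaguely to a measure $J$. If $\varphi$ is supported off $Z$, then \eqref{e:flux} vanishes, because there $\rho_x=\P$ and $\int\chi'=0$. By (i), the restriction of $J$ to $\{w<b-\e\}$ has a first marginal with bounded density, for each $\e>0$. So the first marginal of $J$ is absolutely continuous and carried by $Z$.

It remains to see that $J\ne0$. With $\P_n$-probability tending to $1$, the geodesic lies in $\Lambda_n$, has at most $Cn$ edges, and has at least $c_1n$ edges of weight at most $b-\e$. Consider the decreasing event that some self-avoiding path from $0$ with at most $Cn$ edges has $c_1n/2$ edges of weight less than $a+\e'$. Its probability is at most $Cn(4d)^{Cn}\nu([a,a+\e'])^{c_1n/2}$, which tends to $0$ for small $\e'$. So $J_n(\cC\times[a+\e',b-\e])\ge c_1/4$ for large $n$. This set is compact, so the same bound holds for $J$.
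\end{proof}

\section{Proof of the strict convexity inequality}\label{s:convex}

We prove Proposition \ref{p:convex}. The Pr\'ekopa--Leindler argument averages two coupled configurations and gains a Jacobian factor. This gain vanishes when the coupling is a translation, so by itself it does not control distance. Because $\Theta$ is monotone, a second way of averaging is available. We show that the two gains cannot both be small in a coordinate where the configurations differ.

Number the edges of $\Lambda$ as $1,\dots,N$, and let $u$ be uniform on $(0,1)^N$. Call a measurable map $Y:(0,1)^N\to(a,b)^N$ \emph{triangular} if $Y_i$ depends only on $u_1,\dots,u_i$ and is nondecreasing in $u_i$. The derivative $\partial_iY_i$ then exists almost everywhere. Put $j_i(Y)=f(Y_i)\,\partial_iY_i$.

\begin{lemma}\label{l:triangular}
\begin{enumerate}
\item[(a)] If $Y$ is triangular and lies in a set $K$ almost surely, then $\E\prod_ij_i(Y)\le\P(K)$.
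\item[(b)] If $Q\ll\P$ on $[a,b]^N$, there is a triangular $X$ with law $Q$ such that almost surely $\prod_ij_i(X)=1/\frac{dQ}{d\P}(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For nondecreasing $y:(0,1)\to\R$ and measurable $g\ge0$, we have $\int g(y(s))y'(s)\,ds\le\int g$. Define $g_N=\one_K$ and
\[
g_{i-1}(w_1,\dots,w_{i-1})=\int g_i(w_1,\dots,w_i)f(w_i)\,dw_i .
\]
Then
\[
\int_0^1g_i(Y_1,\dots,Y_i)\,j_i(Y)\,du_i\le g_{i-1}(Y_1,\dots,Y_{i-1}).
\]
Integrate out $u_N,\dots,u_1$ in turn, and note that $g_0=\P(K)$.

(b) This is Knothe's map. Let $q_i(\cdot\mid w_1,\dots,w_{i-1})$ be the successive conditional Lebesgue densities of $Q$. Let $X_i$ be the $u_i$-quantile of $q_i(\cdot\mid X_1,\dots,X_{i-1})$. Then $X$ has law $Q$. Almost surely, the conditional distribution function is differentiable at $X_i$, with derivative $q_i(X_i\mid X_1,\dots,X_{i-1})>0$. Its value at $X_i$ is $u_i$, so the chain rule gives $\partial_iX_i=1/q_i(X_i\mid X_1,\dots,X_{i-1})$. Multiply over $i$.
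\end{proof}

\begin{proof}[Proof of Proposition \ref{p:convex}]
Let $X$ and $X'$ be the maps of Lemma \ref{l:triangular}(b) for the marginals of $Q_0$ and $Q_1$ on $\Lambda$, evaluated at the same $u$. This is our coupling on $\Lambda$; we extend it to the other edges using the conditional laws. Put
\[
K=\Big\{\Theta\ge\frac{s_0+s_1}2\Big\},\qquad\alpha_i=\log\frac{\partial_iX_i}{\partial_iX'_i},\qquad\zeta_i=\log\frac{\lambda(X_i)}{\lambda(X'_i)} .
\]
Define two triangular maps $Y$ and $\tilde Y$ by
\[
Y_i=\frac{X_i+X'_i}2,\qquad\bar F(\tilde Y_i)=\sqrt{\bar F(X_i)\bar F(X'_i)} .
\]
Since $\Theta$ is concave, $Y\in K$. Since $\lambda=-(\log\bar F)'$ increases, $\log\bar F$ is concave. Hence $\bar F(\tilde Y_i)\le\bar F(Y_i)$, that is, $\tilde Y_i\ge Y_i$. As $\Theta$ is nondecreasing, $\tilde Y\in K$ as well.

By log-concavity of $f$,
\[
j_i(Y)\ge\sqrt{f(X_i)f(X'_i)}\ \frac{\partial_iX_i+\partial_iX'_i}2=\sqrt{j_i(X)j_i(X')}\,\cosh\frac{\alpha_i}2 .
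\]
Differentiating the logarithm of the definition of $\tilde Y_i$, and using $f=\lambda\bar F$, gives
\[
j_i(\tilde Y)=\sqrt{\bar F(X_i)\bar F(X'_i)}\ \frac{\lambda(X_i)\partial_iX_i+\lambda(X'_i)\partial_iX'_i}2=\sqrt{j_i(X)j_i(X')}\,\cosh\frac{\alpha_i+\zeta_i}2 .
\]
By Lemma \ref{l:triangular}(b), $\E\log\prod_ij_i(X)=-H(Q_0;\Lambda)$, and likewise for $X'$. Let $\mathcal R$ denote the right side of \eqref{e:convex}. Lemma \ref{l:triangular}(a) and Jensen's inequality, applied to $Y$ and to $\tilde Y$, give
\[
\E\sum_i\log\cosh\frac{\alpha_i}2\le\mathcal R,\qquad\E\sum_i\log\cosh\frac{\alpha_i+\zeta_i}2\le\mathcal R .
\]
The function $\log\cosh$ is even and convex, so
\[
\log\cosh\frac{\zeta_i}4\le\frac12\log\cosh\frac{\alpha_i}2+\frac12\log\cosh\frac{\alpha_i+\zeta_i}2 .
\]
Summing over $i$ and taking expectations proves \eqref{e:convex}.
\end{proof}

\end{document}
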